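\documentclass[reqno]{amsproc}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathscr A}
\newcommand{\BB}{\mathscr B}
\newcommand{\uHH}{\mathscr H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\tr}{^{\mathsf T}}
\newcommand{\one}{\mathbf 1}
\newcommand{\kn}[2]{\left\lceil #1\,;\,#2\right\rfloor}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Kos}{Kos}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}[lem]{Theorem}
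\newtheorem{proposition}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\title[Landau-Ginzburg Mirror Symmetry without Invertibility]{Landau-Ginzburg Mirror Symmetry for Frobenius Algebras and Quantum Connections without Invertibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be a non-degenerate quasi-homogeneous polynomial with general coefficients and any number of monomials, and let $G$ be any admissible group. Transposing the rectangular exponent matrix gives a toric Landau-Ginzburg orbifold $(W\tr,G\tr)$. We construct an isomorphism of Frobenius algebras between its Hochschild cohomology and the algebraic FJRW ring of $(W,G)$. We then prove that this isomorphism extends, on the whole state space, to an isomorphism between the Gauss-Manin connection of any polynomial deformation of $W\tr$ and the FJRW quantum connection.
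\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Landau-Ginzburg mirror symmetry compares the A-model of a quasi-homogeneous singularity $W$ and a symmetry group $G$ with the B-model of a transposed pair $(W\tr,G\tr)$. The A-model is FJRW theory \cite{FJR}. We use its algebraic construction by Polishchuk and Vaintrob \cite{PV}, and we write $\HH_{W,G}$ for its Frobenius algebra. The transposed pair was defined in \cite{BH,Kra} for \emph{invertible} $W$, which has as many monomials as variables.

Francis, Jarvis, Johnson and Suggs \cite{FJJS} proved that the FJRW ring is isomorphic to the orbifolded Milnor ring $\BB_{W\tr,G\tr}$ when $W$ is invertible and the fixed loci of the group elements satisfy a splitting condition. For invertible $W$ and the maximal group, the correspondence is now known in all genera \cite{HLSW,HPSV}. For smaller groups, results that go beyond the Frobenius algebra include \cite{CIR} for Calabi-Yau Fermat polynomials, \cite{HL} for $x^p+y^q$, and \cite{Bas} for ADE singularities.

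Many systems of weights admit no invertible polynomial. Those of $X_1^{25}+X_1X_2^3+X_1X_3^8+X_2^2X_3^3$ are an example. Cordner \cite{Cor} found obstructions to a mirror of the usual kind for non-invertible $W$. One can still transpose the exponent matrix, as in Clarke's construction \cite{Cla}, if the dual group is allowed to have positive dimension. For $W=\sum_{m\in\Delta}c_mX^m$ in $N$ variables, this gives
\[
W\tr=\sum_{j=1}^N\ \prod_{m\in\Delta}Y_m^{m_j},
\]
a function on a GIT quotient stack $\cX$ of $\CC^\Delta$ by $G\tr$. Harder and Lee \cite{HaL} proved the duality of Hodge numbers for such pairs.

We let $\BB_{W\tr,G\tr}$ be the Hochschild cohomology of matrix factorizations of $W\tr$ on $\cX$. For invertible $W$ this is the orbifolded Milnor ring, in its $\ZZ/2$-graded form \cite{BT,Shk}. Write $I\cX$ for the inertia stack and $\star_\tau$ for the FJRW quantum product at $\tau\in\HH_{W,G}$. We prove the following.

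\begin{theorem}\label{mainthm}
Let $W$ be a non-degenerate quasi-homogeneous polynomial with general coefficients, and let $G$ be an admissible group.
\begin{enumerate}
\item There is an isomorphism of Frobenius algebras $\varphi:\BB_{W\tr,G\tr}\to\HH_{W,G}$.
\item Let $\chi^{u_1},\dots,\chi^{u_l}$ be any $G\tr$-invariant monomials, and put $f=\sum s_i\chi^{u_i}$. There are a series $\tau(s)=\sum s_i\varphi(\chi^{u_i})+O(s^2)$ and an isomorphism of $\CC[z][[s]]$-modules
\[
\Phi:\mathbb H^*\bigl(I\cX,(\Omega^\bullet[z][[s]],\ zd+d(W\tr+f)\wedge)\bigr)\longrightarrow\HH_{W,G}[z][[s]]
\]
which reduces to $\varphi$ at $s=z=0$ and satisfies
\[
\Phi\circ\Bigl(z\frac{\partial}{\partial s_i}+\chi^{u_i}\Bigr)=\Bigl(z\frac{\partial}{\partial s_i}+\frac{\partial\tau}{\partial s_i}\star_\tau\Bigr)\circ\Phi .
\]
\end{enumerate}
\end{theorem}

Here ``general'' means non-degenerate with respect to the Newton polytope. This is automatic for invertible $W$, and it excludes no system of weights and no group. Part (2) computes the genus-zero correlators $\langle a,b\psi^k,\tau,\dots,\tau\rangle$ with any number of insertions $\tau=\tau(s)$ and with arbitrary $a$ and $b$. No insertion need be narrow, and no concavity is assumed.

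\begin{remark}
We deform only the function $W\tr$. The theorem therefore determines the entire Frobenius manifold only when functions span $\BB_{W\tr,G\tr}$. We do not treat the other deformations, higher genus, or the comparison of \cite{PV} with the analytic construction of \cite{FJR}.
\end{remark}

The proof describes both state spaces by one family of generators, indexed by lattice points and by faces of the Newton polytope. The complex that produces these generators is Borisov's \cite{Bor1}, and its decomposition by faces follows \cite{BM,Bor2}. We show that the generators have the same three-point functions on both sides and obey the same difference equations. To pass from these equations to the quantum connection we let marked points collide. This idea comes from \cite{CK,RR}, and our wall-crossing argument is a version of Zhou's master space \cite{Zho}.

\section{Review of the Constructions}

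\subsection{Quasihomogeneous polynomials}
Let $W=\sum_{m\in\Delta}c_mX^m$, with $\Delta\subset\NN^N$ and all $c_m\ne0$, have weights $q=(q_1,\dots,q_N)$. Thus $q\cdot m=1$ on $\Delta$. We call $W$ \emph{non-degenerate} if its only critical point is $0$ and it has no monomial $X_iX_j$ with $i\neq j$. Then $\Delta$ spans $\QQ^N$ and $0<q_j\le\frac12$. We write $e_j$ for the standard basis and $|n|=\sum n_j$. Inequalities between vectors are componentwise.

A group $G\subset(\QQ/\ZZ)^N$ of diagonal symmetries is \emph{admissible} if it contains $J=[q]$. Let $\Lambda\subset\QQ^N$ be the preimage of $G$, and let $M\subset\ZZ^N$ be the dual lattice. An element $\gamma\in G$ has a representative $\Theta=\Theta(\gamma)\in[0,1)^N$ and a set of fixed coordinates $I=I(\gamma)$. The restriction $W_I$ of $W$ to $\CC^I$ is non-degenerate.

Let $K$ be the cone spanned by $\Delta$. The \emph{faces} of $\Delta$ are the sets
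\[
F(n)=\{m\in\Delta: n\cdot m=0\},\qquad n\in K^\vee .
\]
A face $F$ spans a cone $K_F$ of dimension $d_F$. It determines a polynomial $W_F=\sum_{m\in F}c_mX^m$, the set $S_F$ of variables occurring in $W_F$, and a finite group $\Gamma_F=(\ZZ^N\cap\spn F)/\ZZ F$. The indecomposable decoupled summands of $W_F$ correspond to faces, which we call the \emph{components} of $F$. We assume throughout that the coefficients are \emph{general}: no $W_F$ with $F\neq\emptyset$ has a critical point in $(\CC^*)^N$.

\begin{defn}
A \emph{label} is a point $n\in\Lambda\cap K^\vee$. It is \emph{standard} if $n\in[0,1]^N$.
\end{defn}
A standard label has the form $\Theta(\gamma)+\sum_{j\in V}e_j$ with $V\subset I(\gamma)$. In that case $W_{F(n)}$ is the restriction of $W$ to $\CC^{I\setminus V}$. For $k\in\ZZ^N$ and a set $Q$ of variables, put
\[
r_Q(k)=\prod_{j\in Q}\frac{\Gamma(k_j-q_j)}{\Gamma(1-q_j)} .
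\]
The factors for $k_j=0,1,2$ are $-1/q_j$, $1$ and $1-q_j$.

\subsection{The A-model}
The Hochschild homology of matrix factorizations of a function $g$ on a smooth variety is computed by $(\Omega^\bullet,dg\wedge)$. Their negative cyclic homology is computed by $(\Omega^\bullet[[\hbar]],\hbar d+dg\wedge)$; see \cite{CKS}. The state space of the A-model is
\[
\HH=\HH_{W,G}=\bigoplus_{\gamma\in G}H^*(\Omega^\bullet_{\CC^I},dW_I\wedge)^G,\qquad I=I(\gamma).
\]
We recall the construction of \cite{PV} in a form that lets certain markings collide.

An \emph{insertion} is a pair $(n,\eta)$. Here $n$ is a label, with face $F$, and $\eta$ is a combination of forms $X^m\vol_F$, where $m\in M\cap\spn F$ is positive on $S_F$. The form $\vol_F$ is the wedge product of the $d\log X^{m'}$ over a basis $m'$ of $\ZZ^N\cap\spn F$. Thus $\eta$ is a regular form on $\CC^{S_F}$, killed by $d$ and by $dW_F\wedge$. We call the insertion
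\begin{itemize}
\item \emph{ordinary} if $n=\Theta(\gamma)$, in which case it represents an element of $\HH$;
\item \emph{interior} if all the $m$ lie in the relative interior of $K_F$;
\item \emph{untwisted} if $F=\emptyset$ and $\eta=1$.
\end{itemize}
For standard $n$, let $\kn{\eta}{n}^A\in\HH$ be the pushforward of $\eta$ along $\CC^{I\setminus V}\subset\CC^I$. It vanishes unless $d_F+2|V|=|I|$. The identity element is $\kn1q^A$.

Let $\pi:C\to T$ be a family of nodal curves of genus zero over a smooth projective base. Let $p_i$ be sections of its smooth locus, carrying insertions $(n_i,\eta_i)$. Untwisted markings may meet each other and may meet interior markings. No other collisions are allowed. A spin structure consists of line bundles $\cL_j$, with orbifold structure only at the nodes, and compatible isomorphisms
\[
\cL^{m}\cong\omega_\pi^{q\cdot m}\Bigl(-\sum_i\bigl((n_i-q)\cdot m\bigr)p_i\Bigr),\qquad m\in M .
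\]
If $2q+\sum(n_i-q)\in\ZZ^N$, each fiber has exactly one spin structure, and we replace $T$ by the stack of spin structures, which has the same cohomology. Otherwise the class below is zero. For $m\in\Delta$ we obtain maps
\begin{equation}\label{eq:monomial}
\cL^m\to\omega_\pi\Bigl(\sum_{i:\,m\in F(n_i)}p_i\Bigr).
\end{equation}

The sum of the residues of $W$ is a function $W_\cV$ on the bundle $\cV=\bigoplus_i\bigoplus_{j\in S_{F(n_i)}}\cL_j|_{p_i}$. Each monomial $X^m$ of $\eta_i$ is also a function on $\cV$. Locally it is a monomial in the fiber coordinates times $\prod_{i'}\delta_{i'}^{(n_{i'}-q)\cdot m}$, where $\delta_{i'}$ is an equation for the collision of $p_i$ with the untwisted marking $p_{i'}$. If $m$ is interior, every function whose $d\log$ occurs in $\vol_F$ divides $X^m$. So $\eta=\bigwedge\eta_i$ is a regular form on $\cV$, killed by $dW_\cV\wedge$.

One represents $R\pi_*\bigoplus\cL_j$ by a map $\beta:A\to B$ of bundles, with an evaluation map $\mathrm{ev}:A\to\cV$. From \eqref{eq:monomial} one constructs a polynomial map $\alpha:A\to B^\vee$ with $\langle\alpha,\beta\rangle=\mathrm{ev}^*W_\cV$. Its components dual to $\cL_j$ have weighted degree $1-q_j$, and $\alpha=\beta=0$ only on the zero section. The Koszul factorization $\{-\alpha,\beta\}$ is the kernel of a functor $\Pi$ from matrix factorizations of $W_\cV$ to complexes on $T$. Put
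\[
c_T=\operatorname{td}\bigl(R\pi_*\textstyle\bigoplus\cL_j\bigr)^{-1}\,\Pi_*(\eta)\in H^*(T).
\]
For stable curves and ordinary insertions these are the classes of \cite{PV}, with the sign convention of \cite{HL}. They form a cohomological field theory with flat identity.

\begin{proposition}\label{prop:axioms}
The classes $c_T$ are well defined and have the following properties.
\begin{enumerate}
\item They commute with base change.
\item At a node they factor as in a cohomological field theory, with ordinary insertions on the two branches.
\item Suppose that a marking with insertion $(n,\eta)$ meets no other, and let $\psi$ be its cotangent class. Then $n_j\psi\,c_T(n,\eta)$ equals $c_T(n+e_j,\eta)$ if $j\notin S_{F(n)}$, and it is zero if $j\in S_{F(n)}$.
\item At such a marking, an insertion with standard label may be replaced by the ordinary insertion $\kn\eta n^A$.
\end{enumerate}
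\end{proposition}
\begin{proof}
For ordinary insertions see \cite[\S\S4--5]{PV}. The construction of $\alpha$ given there, and the proof that choices do not matter, proceed one monomial at a time. Their input is the bundles $\cL_j$ and the maps \eqref{eq:monomial}, and it is immaterial where these maps vanish. The support condition is proved by showing that a common zero of $\alpha$ and $\beta$ is a section $x$ with $\partial_jW(x)=0$ for all $j$. This still forces $x=0$, because \eqref{eq:monomial} is an isomorphism away from the markings.

The class $c_T$ is the fiber integral of $\eta$ against $\operatorname{td}(B)$ times the localized Chern character of $\{-\alpha,\beta\}$ \cite{CFGKS}. This gives (1). The proof of (2) concerns only the node, where nothing has changed.

Replacing $\cL_j$ by $\cL_j(-p)$ adds the component $x_j(p)$ to $\beta$. The kernel is tensored with the corresponding Koszul factor, which gives (4). For (3), note that $c_1(\cL_j|_p)=n_j\psi$. Multiplication by this class amounts to integrating over $\{x_j(p)=0\}$. If $j\notin S_{F(n)}$, the result is the class with label $n+e_j$. If $j\in S_{F(n)}$, then $\eta$ restricts to zero there.
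\end{proof}

\subsection{The B-model}
For $u\in\Lambda$ put $\chi^u=\prod_{m\in\Delta}Y_m^{u\cdot m}$, and put $t_j=\chi^{e_j}$. Then $W\tr=\sum t_j$. The group $G\tr\subset(\CC^*)^\Delta$ is the common kernel of the $\chi^u$.

Fix any regular triangulation $\Sigma$ with vertex set $\Delta$, and regard it as a fan with support $K$. The corresponding GIT quotient $\cX$ is the toric Deligne-Mumford stack of $\Sigma$ in the lattice $M$. It has the volume form $\chi^q\bigwedge d\log t_j$, and it is proper over $\Spec\CC[\Lambda\cap K^\vee]$. We call the fiber over the origin the \emph{core}. It contains the critical locus of $W\tr$, by Lemma \ref{lem:core}. We define
\[
\BB=\BB_{W\tr,G\tr}=\operatorname{Ext}^*(\cO_{\rm diag},\cO_{\rm diag}),
\]
computed in factorizations of $W\tr\otimes1-1\otimes W\tr$ on $\cX\times\cX$.

We also need local and unprojected versions. Let $F$ be a face, with induced triangulation $\Sigma_F$, and let $Q\supset S_F$ be a set of variables. Choose a lattice $M'\subset\ZZ^Q$ of finite index which contains $F$ and on which $q$ is integral. The group $\ZZ^Q/M'$ acts on the toric stack of $(M',\Sigma_F)$ and preserves $\sum_{j\in Q}t_j$. Let $C(F,Q)$ be the direct sum, over the \emph{sectors} $h\in\ZZ^Q/M'$, of the Hochschild cochain complexes twisted by $h$.

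We say that a cochain of torus character $u$ has \emph{weight} $n=u+q$. The part with weights in $n+\ZZ^Q$ does not depend on $M'$, provided that $n$ is integral on $M'$. The algebra $\BB$ is the part of the cohomology of $C(\Delta,\{1,\dots,N\})$ with weights in $\Lambda$ and sectors in $M$. Both statements are the usual orbifold decomposition of Hochschild cohomology \cite{Shk}.

The differential changes weights only by elements of $\NN^Q$. So the weights $\ge n$ span a subcomplex, whose cohomology we denote by $\uHH^{\ge n}(F,Q)$. These spaces are the graded pieces of the Hochschild cohomology of the torus-equivariant family $\sum g_jt_j$ over $\CC[g]$. We use the following standard facts, applied to that family.

\begin{enumerate}
\item[(B1)] \emph{Products} \cite{Shk}. We have $\uHH^{\ge n}\cdot\uHH^{\ge n'}\subset\uHH^{\ge n+n'-q}$. Restriction to open substacks and the K\"unneth isomorphism are multiplicative. If $a$ lies in sector $h$ and $b$ has character $u$ modulo $\ZZ^Q$, then $a$ and $b$ supercommute up to the factor $e^{\pm2\pi i\,u\cdot h}$. The algebra is graded by assigning degree $|u|+\delta/2$ to a cochain of character $u$ and Hochschild degree $\delta$.

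\item[(B2)] \emph{HKR isomorphism} \cite{CKS}. A \emph{box point} is a point $v=\sum_{m\in\sigma}a_mm\in\ZZ^Q$ with $\sigma\in\Sigma_F$ and $0<a_m<1$; we include $v=0$. Let $Z_v$ be the orbit closure of $\sigma$. Contraction with the volume form, followed by the HKR map, identifies $C(F,Q)$ with $\bigoplus_vR\Gamma(Z_v,(\Omega^\bullet,\sum dt_j\wedge))$. This respects the weight filtrations, supports, restrictions and external products. The summand $v$ lies in sector $[v]$.

\item[(B3)] \emph{Serre duality} \cite{Pre,CKS}. The complex with supports in the core also computes $\BB$. It has a trace $\Tr$, which vanishes on all weights other than $-q$. The pairing $\Tr(ab)$ on $\BB$ is non-degenerate.
\end{enumerate}
The trace is normalized in \eqref{eq:trace} below.

\section{The state spaces}

\subsection{Basic setup}
Let $\mathcal P_F$ be the ring of polynomial functions on $\spn F$, with linear functions in degree $2$. A \emph{pure sheaf} $R$ assigns to each face $F$ a finitely generated free graded $\mathcal P_F$-module $R(F)$, with restriction maps, such that $R(F)\to R(\partial F)$ is onto. Write $R(F,\partial F)$ for the kernel.

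\begin{proposition}[\cite{BBFK,BL,Kar}]\label{prop:decomp}
Choose graded subspaces $L_F\subset R(F,\partial F)$ that map isomorphically onto the image of $R(F,\partial F)$ in $R(F)\otimes_{\mathcal P_F}\CC$. These inclusions extend to an isomorphism $\bigoplus_FL_F\otimes\IC_F\cong R$. Any such decomposition over the faces of one face extends to all of $\Delta$.

Here $\IC_F$ is a pure sheaf, independent of $R$, with $\IC_F(F)=\mathcal P_F$ and $\IC_F(F')=0$ unless $F'\supset F$. For $F'\supsetneq F$, the module $\IC_F(F')$ is generated in degrees less than $d_{F'}-d_F$.
\end{proposition}

We need two examples, both taken from \cite{BM}.

The first is $R^A(F)=\CC[K_F\cap\ZZ^N]$, on which the $j$th coordinate function acts as $X_j\partial_jW_F$. It is free because the coefficients are general. We regard an element of $L^A_F$ as a form by multiplying it by $\vol_F$.

The second is $R^B=\bigoplus_vR_v$, summed over the box points. If $v$ belongs to the simplex $\sigma$, then $R_v(F)$ is the ring of piecewise polynomial functions on the star of $\sigma$ in $\Sigma_F$. It is zero if $\sigma\not\subset F$. The Hilbert function of the space $L_F$ of $R_v$ is symmetric about $d_F-|\sigma|$ \cite{Kar}.

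Both $L_F^A$ and $L_F^B$ are graded by $\Gamma_F$, and
\begin{equation}\label{eq:dimL}
\dim L^A_{F,c}=\dim L^B_{F,c}\qquad(c\in\Gamma_F).
\end{equation}
Indeed, on every face of $F$ the $c$-parts of both sheaves have a basis indexed by the lattice points of class $c$. After shifting $R_v$ by $2q\cdot v$ they have the same Hilbert functions, and these determine the multiplicities by induction on faces.

In both examples $R(F)$ and $R(F,\partial F)$ are tensor products over the components of $F$. We choose $L_F$ to be the corresponding tensor product, and we give it parity $d_F$. We write $L_F^G$ for the sum of the $L_{F,c}$ with $c$ represented in $M$.

\begin{defn}
For a pure sheaf $R$, put
\[
\cC(R)=\bigoplus_{\text{labels }n}\chi^n\,R(F(n))\otimes{\textstyle\bigwedge^\bullet}\CC^N,
\qquad d_z=\partial+\sum_jt_j\,e_j\wedge{}+z\,n\wedge .
\]
Here $\partial$ is the Koszul differential sending $e_j$ to the $j$th coordinate function, and $t_j$ acts by raising $n$ and restricting. The cohomological degree is the sum of the degrees in $R$ and in $\bigwedge^\bullet$. When $z$ is not mentioned, the differential is $d_0$. For $F=F(n)$ and $\lambda\in L_F$, define the \emph{generator}
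\[
\kn\lambda n=\chi^n\lambda\otimes\det(F^\perp).
\]
It is a $d_z$-cocycle. We put $\kn\lambda n=0$ if $\lambda\in L_F$ and $F(n)\subsetneq F$.
\end{defn}

The same definition applies to a pair $(F,Q)$, with weights in $K_F^\vee$. So do the next lemma and the first part of Lemma \ref{lem:top}.

\begin{lem}\label{lem:model}
The complex $(\cC(R_v)[z],d_z)$ computes $R\Gamma(Z_v,(\Omega^\bullet[z],zd+dW\tr\wedge))$. The identification respects weights and multiplication by functions, and $d\chi^u\wedge$ corresponds to $\chi^u\,u\wedge$.
\end{lem}
\begin{proof}
Let $v$ belong to $\sigma$, and consider the chart of a cone $\sigma'\supset\sigma$. Forms of weight $n$ exist when $n\in\sigma^\perp$ is non-negative on $\sigma'$. They then form the space $\bigwedge^\bullet\rho^\perp$, where $\rho=\sigma'\cap n^\perp$ \cite{Dan}. This space is resolved by the Koszul complex $\mathcal P_\rho\otimes\bigwedge^\bullet\CC^N$, compatibly with all the operators in the statement.

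Split the resulting \v Cech complex according to Stanley-Reisner monomials. Each summand is the weight-$n$ part of the \v Cech complex of the structure sheaf of an orbit closure. Since $K$ is convex, Demazure vanishing shows that its cohomology is $\CC$, in degree zero, if $n\in K^\vee$, and is zero otherwise.
\end{proof}

\begin{lem}\label{lem:top}
\mbox{}
\begin{enumerate}
\item The cohomology of $\cC(\IC_F)$, and of each subcomplex $\cC^{\ge n}(\IC_F)$, lies in degrees at most $N-d_F$. In that degree it is spanned by generators.
\item If $L_F^B\neq0$, then $E_F:=H^*(\cC(\IC_F))$ is finite-dimensional and lies in degree $N-d_F$.
\end{enumerate}
\end{lem}
\begin{proof}
In a weight with face $F'$, the cohomology of $\partial$ is $(\IC_F(F')\otimes_{\mathcal P_{F'}}\CC)\otimes\bigwedge^\bullet F'^\perp$. By Proposition \ref{prop:decomp} it lies in degrees at most $N-d_F$, and equality occurs only for a generator. The spectral sequence of the filtration by $|n|$ gives (1).

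Each $Z_v$ is a component of a fixed locus, so the critical locus of $W\tr|_{Z_v}$ is proper. By Serre duality, $H^*(\cC(R_v))=\bigoplus L_F\otimes E_F$ is finite-dimensional and has mean degree $\dim Z_v=N-|\sigma|$. Each non-zero $L_F$ has mean degree $d_F-|\sigma|$. In view of (1), this forces (2).
\end{proof}

Thus $\BB=\bigoplus_F(L_F^B)^G\otimes E_F$. We write $\kn\lambda n^B$ for the class of a generator.

\subsection{Reduction to standard labels}
For a label $n$, let $n^\circ\equiv n\pmod{\ZZ^N}$ be the standard label with $n_j^\circ=0$ when $n_j\in\ZZ_{\le0}$ and $n_j^\circ=1$ when $n_j\in\ZZ_{\ge1}$. Then $F(n^\circ)\subset F(n)$, with equality if $n$ vanishes on $S_{F(n)}$.

\begin{proposition}\label{prop:reduce}
Suppose that $L_F^B\ne0$. The module $H^*(\cC(\IC_F)[z],d_z)$ is free over $\CC[z]$, and in it
\begin{equation}\label{eq:reduce}
\kn\lambda n=\begin{cases}
(-z)^{|n|-|n^\circ|}\displaystyle\prod_j\frac{\Gamma(n_j)}{\Gamma(n_j^\circ)}\ \kn{\lambda}{n^\circ}&\text{if $n$ vanishes on $S_F$,}\\
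0&\text{otherwise.}
\end{cases}
\end{equation}
A ratio of two poles is understood as a limit. There is an isomorphism $\theta$ from this module to $E_F[z]$ that fixes the generators with standard labels. Moreover, $\cC^{\ge0}(\IC_F)\subset\cC(\IC_F)$ is a quasi-isomorphism.
\end{proposition}
\begin{proof}
The generators span $E_F$ and are $d_z$-cocycles. Hence the module has no $z$-torsion, and its quotient by $z$ is $E_F$. Give $\chi^n$ degree $|n|$, give $z$ degree $1$, and give linear functions and the $e_j$ degree $-1$. This grading is preserved by $d_z$, and it is bounded below in each cohomological degree by Lemma \ref{lem:count}. So the module is free and is spanned by generators.

Contract $\det(F^\perp)$ with the $j$th coordinate and apply $d_z$. This gives the relation
\begin{equation}\label{eq:difference}
\kn{\lambda}{n+e_j}=-z\,n_j\kn\lambda n,
\end{equation}
whose left side is zero for $j\in S_F$. Formula \eqref{eq:reduce} follows by comparing both $n$ and $n^\circ$ with $\max(n,n^\circ)$. The power of $z$ is non-negative by Lemma \ref{lem:count}. Therefore the cohomology of $\cC^{\ge0}[z]$ maps onto that of $\cC[z]$.

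Define rational functions $g_a(t)$ by $g_a=1$ for $0\le a<1$ and $g_{a+1}=(t-za)g_a$, and expand them in $z^{-1}$. For $n\equiv\Theta\in[0,1)^N$ put
\[
\theta(\chi^n\,x)=\chi^\Theta\prod_jg_{n_j}(t_j)\,x .
\]
Only weights $n'\ge n^\circ$ occur, and these have $F(n')\subset F(n)$, so the formula makes sense. The recursion says that $\theta$ is a chain map from $(\cC[z],d_z)$ to $(\cC^{\ge0}((z^{-1})),d_0)$. It fixes standard weights and restricts to a unitriangular isomorphism $(\cC^{\ge0}[z],d_z)\to(\cC^{\ge0}[z],d_0)$. Hence the surjection above is also injective. The remaining claims follow, the last by setting $z=0$.
\end{proof}

In the coset $-q+\ZZ^N$ the complex $\cC^{\ge0}(R^B)$ is the Koszul complex of $t_1,\dots,t_N$. So the corresponding part of $\BB$ is one-dimensional. It is spanned by the function $\chi^{\one-2q}$, where $\one=(1,\dots,1)$, and it lies in the summand $F=\emptyset$. We normalize $\Tr$ to be $1$ on this function. By \eqref{eq:reduce}, a regular function $\chi^{k-2q}$ with $k\in\ZZ^N$ then has
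\begin{equation}\label{eq:trace}
\Tr(\chi^{k-2q})=\begin{cases}r_{\{1,\dots,N\}}(k)&\text{if }|k|=N,\\0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{The A-model state space}
\begin{proposition}\label{prop:Astate}
There is an isomorphism $\bigoplus_F(L_F^A)^G\otimes E_F\to\HH$ which sends each standard generator $\kn\lambda n$ to $\pm\kn\lambda n^A$.
\end{proposition}
\begin{proof}
Consider the part of $\cC^{\ge0}(R^A)$ with weights in the coset $\gamma$. The variables $t_j$ with $j\notin I$ contribute a Koszul complex with one-dimensional cohomology. After dualizing the exterior algebra, what remains is
\[
\bigoplus_{m\in K\cap\ZZ^I}X^m\,\CC[t_j:j\in I,\ m_j=0]\otimes{\textstyle\bigwedge^\bullet}\langle d\log X_j:j\in I\rangle,
\]
with differential $dW_I\wedge{}+\sum t_j\iota_{X_j\partial_j}$. This resolves the subcomplex $\Omega_K\subset(\Omega^\bullet_{\CC^I},dW_I\wedge)$ of forms whose torus characters lie in $K$. Multiplication by $t_j$ represents the connecting map of the residue sequence along $X_j=0$, which is the pushforward. So we obtain a map to $\HH$ with the stated effect on generators.

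To see that it is onto, subdivide the dual cone of $K\cap\mathbb R^I$ simplicially, with the positive orthant as one of the cones. The resulting toric variety contains $\CC^I$ as an open subset, and $W_I$ extends to it. The origin is an isolated critical point, so the hypercohomology of $(\Omega^\bullet,dW_I\wedge)$ on this variety surjects onto that on $\CC^I$. By the proof of Lemma \ref{lem:model}, its classes are represented with characters in $K$. Their restrictions therefore come from $\Omega_K$.

The source has dimension $\dim\BB$, by \eqref{eq:dimL} and Proposition \ref{prop:reduce}. By freeness, this is the dimension of the twisted de Rham cohomology of $(I\cX,W\tr)$. Harder and Lee \cite[Thm.~1.1]{HaL} prove that two quasi-projective simplicial stacky fans in dual lattices, which are convex and pair non-negatively, define Landau-Ginzburg models whose orbifold twisted cohomologies have the same dimension. We apply this to $\Sigma$ in $M$ and to the cone generated by $e_1,\dots,e_N$ in $\Lambda$. It gives $\dim\BB=\dim\HH$, so our map is bijective.
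\end{proof}

Call a pair $(F,c)$ \emph{occupied} if $L_{F,c}$ is a non-zero summand of $L_F^G$ and $E_F\neq0$. The occupied pairs are the same on both sides. For such a pair there is a standard label $n$ for which $\lambda\mapsto\kn\lambda n$ is injective on $L_{F,c}$, on both sides.

\section{Computations in $\BB_{W\tr,G\tr}$}

\subsection{Linked triples}
Let $n_1,n_2,n_3$ be standard labels with faces $F_1,F_2,F_3$, and put
\[
k=n_1+n_2+n_3-q,\qquad S=S_{F_1}\cup S_{F_2}\cup S_{F_3}.
\]
On either side, a three-point function with these labels vanishes unless $k\in\ZZ^N$. We assume this from now on, and it implies $k\ge0$. We call the triple \emph{linked} if $k$ vanishes on $S$.

In a linked triple, every $m\in\Delta$ supported in $S$ has $\sum n_i\cdot m=1$, so it lies in exactly two of the $F_i$. On the variables of $F_{12}=F_1\cap F_2$ we have $(n_1,n_2,n_3)=(0,0,q)$, and similarly for $F_{13}$ and $F_{23}$. Hence these three faces involve disjoint sets of variables. Their union is the face $F_*=F(k)$, and $k\cdot m\ge2$ for $m\notin F_*$.

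Each component of $F_*$ is a component of exactly two of the $F_i$. Suppose that we are given a bilinear form $b_F$ on $L_F$ for every indecomposable face $F$. For $\lambda_i\in L_{F_i}$ we then define $b(\lambda_1,\lambda_2,\lambda_3)$ by contracting each pair of matching tensor factors, with the Koszul sign rule. The forms we use will pair $L_{F,c}$ only with $L_{F,-c}$, and will satisfy
\begin{equation}\label{eq:sym}
b_F(\lambda',\lambda)=(-1)^{d_F}e^{\pm2\pi i\,q\cdot c}\,b_F(\lambda,\lambda'),\qquad\lambda\in L_{F,c},
\end{equation}
with the sign in the exponent independent of $F$.

\subsection{Three-point functions}
\begin{proposition}\label{prop:B3}
There are forms $b^B_F$ as above such that, for $\lambda_i\in(L^B_{F_i})^G$,
\begin{equation}\label{eq:three}
\bigl\langle\kn{\lambda_1}{n_1},\kn{\lambda_2}{n_2},\kn{\lambda_3}{n_3}\bigr\rangle=r_{S^c}(k)\,b(\lambda_1,\lambda_2,\lambda_3)
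\end{equation}
if the triple is linked and $|k|=N-d_{F_*}$. In all other cases the left side is zero.
\end{proposition}
\begin{proof}
\emph{Unlinked triples.} Suppose, say, that $k\cdot m>0$ for some $m\in F_1$. The complex $\cC(\IC_{F_1})$ has weights in $F_1^\perp$, and it is killed by every $\chi^u$ with $u\notin F_1^\perp$. Its local cohomology complex at the origin therefore has weights in $F_1^\perp$ as well. This complex still computes $E_{F_1}$, which is finite-dimensional and graded. So $\kn{\lambda_1}{n_1}$ has a representative supported in the core, with weights in $F_1^\perp+\NN^N$.

The product of the other two factors has weights $\ge n_2+n_3-q$. Hence every weight $n$ of the triple product satisfies $(n+q)\cdot m\ge k\cdot m>0$. The trace vanishes by (B3).

\emph{Localization.} Let $F$ be a face, and let $n\in\Lambda$ satisfy $n\cdot m\ge1$ for all $m\notin F$. In weights $\ge n$, the complexes $\cC$ for $\Sigma$ and for $\Sigma_F$ coincide. By Lemma \ref{lem:model}, restriction to the open substack of $\Sigma_F$ is an isomorphism on $\uHH^{\ge n}$. That substack has a torus factor with coordinates $t_j$, $j\notin S_F$, and $\uHH^{\ge n}$ of this factor is spanned by one monomial. Multiplying by that monomial, we get an isomorphism
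\[
\epsilon_n:\uHH^{\ge n|_{S_F}}(F,S_F)\to\uHH^{\ge n}(\Delta,\{1,\dots,N\}).
\]
It respects the decomposition of Proposition \ref{prop:decomp} and the top degree in Lemma \ref{lem:top}(1), and it takes generators to generators. We identify $\lambda\in L_F$ with its generator of weight $0$ in $\uHH^{\ge0}(F,S_F)$, in such a way that tensor products become external products. Then $\kn\lambda n=\epsilon_n(\lambda)$ for standard $n$ with face $F$.

\emph{The forms.} Let $F$ be indecomposable, and let $x\in\uHH^{\ge-q}(F,S_F)$. Take the top-degree part of the $\IC_\emptyset$-component of $x$. Write it as a function $\sum a_\kappa\chi^{\kappa-2q}$ with $\kappa\in\NN^{S_F}$, choosing the coefficients linearly and homogeneously in $x$. Put
\[
\ell_F(x)=\sum a_\kappa\,r_{S_F}(\kappa),\qquad b^B_F(\lambda,\lambda')=\ell_F(\lambda\lambda').
\]
The functional $\ell_F$ vanishes on non-trivial sectors, and (B1) gives \eqref{eq:sym}.

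\emph{Linked triples.} Restrict to $\Sigma_{F_*}$. There $\kn{\lambda_1}{n_1}$ is the external product of $\lambda_1$, the identity on $F_{23}$, and a monomial; this can be checked after restricting further to $\Sigma_{F_1}$. The same holds for the other two factors. So the triple product is $\epsilon_{k-q}(x)$, where $x=\lambda_1\lambda_2\lambda_3$ is computed in the tensor product of the algebras of the components of $F_*$.

Decompose $R^B$ over $F_*$ by the tensor product of the decompositions over its components, and extend this decomposition to $\Delta$. The parts of $x$ below the top degree map to zero in $\BB$, by Lemma \ref{lem:top}(2). The parts belonging to non-empty faces also map to zero, since the coset $-q+\ZZ^N$ involves only $F=\emptyset$. What remains is a function $\sum a_\kappa\chi^{\kappa+k-2q}$, in which $|\kappa|=d_{F_*}$ by homogeneity. Now apply \eqref{eq:trace} and the identity $r_{\{1,\dots,N\}}(\kappa+k)=r_S(\kappa)\,r_{S^c}(k)$.
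\end{proof}

\section{Computations in $\HH_{W,G}$}
We keep the notation of the previous section. Our insertions are $d$-closed, so they lift to negative cyclic homology. A three-point function is the value at $\hbar=0$ of the corresponding functional on these lifts. After inverting $\hbar$, that functional is horizontal for the Gauss-Manin connection in any family of kernels.

\subsection{A selection rule}
\begin{lem}\label{lem:Avanish}
If the triple is not linked, then $\langle\kn{\lambda_1}{n_1}^A,\kn{\lambda_2}{n_2}^A,\kn{\lambda_3}{n_3}^A\rangle=0$.
\end{lem}
\begin{proof}
Suppose that $k_j>0$ and $m_j>0$ for some $m\in F=F_1$. If $m$ were in $F_2$, we would have $k_j=n_{3,j}-q_j<1$. So $m\notin F_2$, and likewise $m\notin F_3$.

Let the coefficients of $W$ vary, keeping the forms $\lambda_i$ fixed. It suffices to prove the vanishing in twisted de Rham cohomology, for generic coefficients. The polynomials $W_{F_2}$ and $W_{F_3}$ do not involve $c_m$, so the second and third insertions are horizontal along the lines on which only $c_m$ varies. Contracting with them gives a functional on $H^*(\CC^I;W_I)$ that is horizontal along these lines. Here $I$ and $V$ are those of $n_1$.

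Let $Y=\Spec\CC[K_F\cap\ZZ^N]$, with toric boundary $\partial Y$, and put $d=d_F$. Since $\lambda_1$ is interior, the first insertion lies in the image of
\[
H^d(Y,\partial Y;W_F)\to H^d(\CC^{I\setminus V};W_F)\to H^{d+2|V|}(\CC^I;W_I)(|V|).
\]
These maps are horizontal morphisms of exponential mixed Hodge structures, and the last space is pure of weight $d$. So the composite factors through the top weight quotient of the first space. This quotient is the intersection cohomology $IH^d(Y;W_F)$; see \cite{DL,Rei}.

As the coefficients vary, $IH^d(Y;W_F)$ is the generic fiber of the Fourier transform of the direct image of the intersection complex under the finite map $Y\to\CC^F$. That direct image is a sum of simple modules, none of which is supported in the hyperplane $X^m=0$. Hence no simple summand of the local system is constant along the $c_m$-lines. In the dual local system, the sections that are invariant along these lines form a local subsystem, which must therefore be zero. So our functional vanishes on the first insertion.
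\end{proof}

\subsection{Three-point functions}
For a tuple $h$ of quasi-homogeneous polynomials, let $\Kos(h)$ be the complex $(\bigwedge^\bullet,h\wedge)$, with $\bigwedge^0$ even. Consider a functional on our forms whose kernel contains a factor $\Kos(h)$, which serves to cut the critical locus down to the origin. We use two rules.
\begin{enumerate}
\item[(a)] The functional depends on $h$ only through the degrees of its entries. Indeed, the permitted tuples of given degrees form a Zariski open subset of a vector space, and the functional is horizontal.
\item[(b)] Replacing $h_i$ by $h_i^a$ multiplies the functional by $a$. A zero entry makes it vanish. Both statements follow from additivity in the kernel.
\end{enumerate}

Let $\zeta=(e^{\pi iq_j})_j$, so that $\zeta^*W=-W$ and $\zeta^2=J$. For a face $F$, let $e_F$ be the dimension of $\Crit(W_F)\subset\CC^{S_F}$. Choose $e_F$ polynomials $h$ of a common degree $D$ whose only common zero on $\Crit(W_F)$ is the origin. Define $b_F^A$ to be $D^{-e_F}$ times the form induced by the functor
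\[
(E,E')\mapsto\Gamma\bigl(\CC^{S_F},E\otimes\zeta^*E'\otimes\Kos(h)\bigr).
\]
By (a) and (b), this form is independent of choices and invariant under the diagonal symmetries of $W_F$. Pulling back by $\zeta^{-1}$ exchanges $E$ and $E'$ up to the action of $J$, which gives \eqref{eq:sym}.

\begin{proposition}\label{prop:A3}
With the forms $b_F^A$, the statement of Proposition \ref{prop:B3} holds in $\HH$ whenever the $\lambda_i$ belong to occupied pairs.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:Avanish} we may assume that the triple is linked. We compute on $\PP^1$ with the labels $n_i$, so that $\cL_j=\cO(-k_j)$. Let $U=\{j\notin S:k_j=0\}$. Then $\ker\beta=\CC^S\times\CC^U$.

Splitting off the image of $\beta$ reduces $\{-\alpha,\beta\}$ to a complex $\Kos(h)$ on $\ker\beta$. The tuple $h$ has $k_j-1$ entries of degree $1-q_j$ for each $j$ with $k_j\ge2$. Let $a$ be its length. Differentiating $\langle\alpha,\beta\rangle=\mathrm{ev}^*W_\cV$ shows that the other components of $\alpha$ vanish at the points of $\ker\beta$ that evaluate to critical points. So the only zero of $h$ among these points is the origin.

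The evaluation map forgets $\CC^U$. It embeds each block $\CC^{S_{F_{ab}}}$ as the graph of a diagonal matrix between the markings $a$ and $b$. The spin structure is induced from the subgroup generated by the $[n_i]$, which acts on each block through powers of $J$. Trivialize at the markings accordingly. A Laurent monomial of weighted degree zero in the sections of one block is then a constant function on $\PP^1$. Hence the diagonal matrix lies in the one-parameter group of $q$. It changes the sign of $W_{F_{ab}}$, so it is an odd power of $\zeta$.

We may replace this power by $\zeta$. Indeed, $[n_2]$ acts as $J$ on the block $F_{13}$ and trivially on the block $F_{12}$, so the $G$-invariant form $\lambda_1$ is $J$-invariant on each block separately. The same holds for $\lambda_2$ and $\lambda_3$.

Put $e=e_{F_*}$. We claim that $\partial_jW$ vanishes on $\Crit(W_{F_*})\times\CC^U$ unless $k_j\ge2$. A monomial $m$ that contributes to $\partial_jW$ there has $k\cdot m=k_j$, and $k\cdot m\le1$ forces $m\in F_*$. This proves the claim. Since $W$ is non-degenerate, it follows that
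\[
a\ge\#\{j:k_j\ge2\}\ge|U|+e .
\]
If $a=|U|+e$, then $k_j\le2$ for all $j$.

Raise the entries of $h$ to a common, sufficiently divisible degree $D$. By (a), we can then replace them by the following: the powers $X_u^{D/q_u}$ for $u\in U$, tuples that define $b^A_F$ for the components $F$ of $F_*$, and $a-|U|-e$ zeros. By (b), the correlator vanishes if $a>|U|+e$. Otherwise, since $\Kos(X_u^{D/q_u})$ has Euler characteristic $-D/q_u$, it equals
\[
\prod_{k_j=2}\frac{1-q_j}{D}\ \prod_{u\in U}\frac{-D}{q_u}\ D^e\,b(\lambda_1,\lambda_2,\lambda_3)=r_{S^c}(k)\,b(\lambda_1,\lambda_2,\lambda_3).
\]

The condition $a=|U|+e$ says that $|k|=N-(|S|-e)$. It remains to show that $|S|-e=d_{F_*}$. Each component of $F_*$ occurs in exactly two of the $F_i$, so it suffices to prove $|S_F|-e_F=d_F$ for an occupied face $F$. Take $n_3=q$ in what we have proved. A non-zero generator with face $F$ must pair non-trivially with another generator with face $F$. Both satisfy $d_F+2|V|=|I|$, which gives $|k|=N-d_F$ for this pair. Hence $|S_F|-e_F=d_F$.
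\end{proof}

\section{Algebra homomorphism}

\begin{proof}[Proof of Theorem \ref{mainthm}(1)]
Take $n_3=q$ in \eqref{eq:three}. On either side, generators belonging to $(F,c)$ pair only with generators belonging to $(F,-c)$, and they pair through the tensor product of the forms of the components of $F$. The pairings on $\HH$ and $\BB$ are non-degenerate. So if $(F,c)$ is occupied, then $(F,-c)$ is occupied, and this tensor product is a perfect pairing. It follows that $b^A_{F'}$ and $b^B_{F'}$ are perfect on $L_{F',c'}\times L_{F',-c'}$ for every component $(F',c')$ of an occupied pair.

A perfect graded form satisfying \eqref{eq:sym} is determined up to isometry by its graded dimension. It is hyperbolic when $c'\ne-c'$, and it is symmetric or alternating, as prescribed by \eqref{eq:sym}, when $c'=-c'$. By \eqref{eq:dimL}, we can choose isometries $\varphi_{F'}:L^B_{F',c'}\to L^A_{F',\pm c'}$ on these pieces. We use one sign for all $F'$, chosen so that the exponents in \eqref{eq:sym} agree. Let $\varphi_F$ be the tensor product of these isometries, and define
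\begin{equation}\label{eq:mirror}
\varphi\bigl(\kn\lambda n^B\bigr)=\kn{\varphi_F\lambda}{n}^A
\end{equation}
for standard $n$ and occupied $(F,c)$.

These generators span both algebras. By Propositions \ref{prop:B3} and \ref{prop:A3} they have the same three-point functions, and hence the same pairings. On each side, the linear relations among them form the radical of the pairing. So $\varphi$ is well defined and bijective. It preserves the identity, the pairing and the product.
\end{proof}

\section{The quantum connection}

\subsection{Two-point functions}
Let $\CC^*$ act on $\PP^1$ with tangent weight $z$ at $0$. Place an interior insertion $(n,\eta)$ at $0$ and an ordinary insertion $a$ at $\infty$. Write the resulting equivariant class as $\langle\Psi(n,\eta),a\rangle$, with $\Psi(n,\eta)\in\HH[[z]]$. Equivariant classes are defined by the usual projective approximations.

If $n$ is ordinary, the kernel is the graph of $\zeta$, which defines the pairing. So $\Psi(n,\eta)=\kn\eta n^A$ for standard $n$, by Proposition \ref{prop:axioms}(4). Part (3) of that proposition, with $\psi=-z$, is the difference equation \eqref{eq:difference}. Hence $\Psi$ satisfies \eqref{eq:reduce}. In particular it is a polynomial in $z$, and
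\begin{equation}\label{eq:Psi}
\Psi(n,\varphi_F\lambda)=\varphi\,\theta\bigl(\kn\lambda n\bigr)
\end{equation}
for all labels $n$ with face $F$ and all occupied $(F,c)$.

Let $P$ be a non-empty set of markings. Suppose that one of them is interior, with face $F$ and form $\eta$, and that the others are untwisted. We allow $F=\emptyset$. When all of $P$ collides, we get a single marking with label
\[
n_P=q+\sum_{i\in P}(n_i-q).
\]
If $F(n_P)=F$, the form restricts to $\eta$. Otherwise some collision equation $\delta_i$ divides every monomial of $\eta$, and the form restricts to zero. In that case we put $\Psi(n_P,\eta)=0$, in agreement with our convention for generators. Define
\[
\mathcal I_P(z)=z^{1-|P|}\,\Psi(n_P,\eta),
\]
and let $\mu_P(z)$ be its polynomial part.

\subsection{Wall-crossing}
Let $H$ be a Hassett space \cite{Has} of weighted stable curves of genus zero. Its markings are those of $P$, together with some ordinary markings of weight $1$. A subset of $P$ may collide when its total weight is at most $1$.

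\begin{lem}\label{lem:wall}
For any monomial $\Xi$ in the cotangent classes of the ordinary markings,
\[
\int_Hc_H\,\Xi=\sum\bigl\langle\mu_{P_1}(-\psi),\dots,\mu_{P_r}(-\psi),\ \text{ordinary insertions with }\Xi\bigr\rangle .
\]
The sum is over the partitions of $P$ into subsets $P_i$ that may collide, and the brackets are genus-zero FJRW correlators.
\end{lem}
\begin{proof}
Increase the weights to $1$ along a generic path, so that the walls are crossed one at a time. At a wall, one subset $P'$, of size $a\ge2$, stops being allowed to collide. The new space $H^+$ is the blow-up $p:H^+\to H^-$ along the locus $i:Z\to H^-$ where $P'$ collides. Let $E$ be the exceptional divisor. The locus $Z$ is a Hassett space with one new marking of weight $1$. If $\psi$ is the cotangent class at that marking, the normal bundle of $Z$ has $a-1$ Chern roots, all equal to $-\psi$.

Let $T$ be the blow-up of $H^-\times\PP^1$ along $Z\times0$. Let $\CC^*$ act on $\PP^1$ with tangent weight $t$ at $0$. The fixed loci in $T$ are $H^-$, $H^+$ and $Z$. Their normal bundles have Euler classes
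\[
-t,\qquad t-E,\qquad t(-\psi-t)^{a-1}.
\]

Pull the universal curve of $H^-$ back to $T$. Over the exceptional divisor, blow up the common position of the markings $P'$. This gives an equivariant family on $T$, which restricts to the universal families on $H^-$ and $H^+$. Over $Z$ it has a rational tail on which all of $P'$ lies at one fixed point, with tangent class $z=-\psi-t$. By Proposition \ref{prop:axioms}(1) and (2), the class $c_T$ restricts to $c_{H^-}$, to $c_{H^+}$, and to $c_Z$ with the insertion $\Psi(n_{P'},\eta)$ evaluated at this value of $z$.

By the localization formula, the pushforward of $c_T$ to $H^-$ is
\[
-\frac{c_{H^-}}{t}+p_*\frac{c_{H^+}}{t-E}+\frac1t\,i_*c_Z\bigl(\mathcal I_{P'}(-\psi-t)\bigr).
\]
This is a polynomial in $t$, so its coefficient of $t^{-1}$ vanishes:
\[
c_{H^-}=p_*c_{H^+}+i_*c_Z\bigl(\mu_{P'}(-\psi)\bigr).
\]

The same argument applies with $a=1$ to a marking that meets no other, with $Z=H^-$ and $H^+$ empty. It replaces that marking by the ordinary insertion $\mu_{P'}(-\psi)$. Cotangent classes at markings of weight $1$ are compatible with $p$ and $i$. The lemma follows by induction on $|P|$ and on the number of walls.
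\end{proof}

Below, $\epsilon$ and $\epsilon^\vee$ run through dual bases of $\HH$.

\begin{proposition}\label{prop:I}
We have
\[
\mathcal I_P(z)=\mu_P(z)+\sum_{\substack{P=P_1\sqcup\dots\sqcup P_r\\ r\ge2}}\ \sum_\epsilon\Bigl\langle\mu_{P_1}(-\psi),\dots,\mu_{P_r}(-\psi),\frac{\epsilon}{z-\psi}\Bigr\rangle\,\epsilon^\vee,
\]
where the partitions are unordered.
\end{proposition}
\begin{proof}
Let $a=|P|$. The case $a=1$ holds because $\Psi$ is a polynomial. For $a\ge2$, take one ordinary marking $\infty$, and choose weights for which exactly the proper subsets of $P$ may collide. Then $H=\PP^{a-2}$. Its homogeneous coordinates are the positions $p_2,\dots,p_a$ on the affine line with $p_1=0$, and $\psi_\infty$ is the hyperplane class $h$.

The family extends to a larger projective space with coordinates $(p_2,\dots,p_a,y_1,\dots,y_R)$. On the subspace $p_2=\dots=p_a=0$ its class is $\langle\Psi(n_P,\eta),\epsilon\rangle$ with $z=h$. Taking $R$ large, we conclude that $c_H$ is the same polynomial in $h$. Therefore
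\[
\sum_\epsilon\epsilon^\vee\int_H\frac{c_H}{z-h}
\]
is the part of $z^{1-a}\Psi(n_P,\eta)$ with negative powers of $z$. Now apply Lemma \ref{lem:wall}.
\end{proof}

\subsection{The general case}
\begin{proof}[Proof of Theorem \ref{mainthm}(2)]
Let $\mathcal G$ be the source of $\Phi$. By Lemma \ref{lem:model}, it is computed by adding $\sum s_i\chi^{u_i}u_i\wedge$ to $d_z$. The generators remain cocycles. By Proposition \ref{prop:reduce}, $\mathcal G$ is therefore free over $\CC[z][[s]]$ on any set of standard generators that form a basis of $\BB$.

Multiplication by $e^{f/z}$ takes the deformed differential to the undeformed one, and it takes $z\partial_{s_i}+\chi^{u_i}$ to $z\partial_{s_i}$. So we have an injective map
\[
\mathcal I=\varphi\circ\theta\circ e^{f/z}:\mathcal G\to\HH[z^{\pm1}][[s]]
\]
that trivializes the connection. By \eqref{eq:Psi}, it sends a generator to
\[
\mathcal I\bigl(\kn\lambda n\bigr)=\sum_{a\ge0}\ \sum_{i_1,\dots,i_a}\frac{s_{i_1}\cdots s_{i_a}}{a!\,z^a}\,\Psi(n+u_{i_1}+\dots+u_{i_a},\varphi_F\lambda).
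\]
Let $\nu(z)$ be the polynomial part of this series. Let $\mu(z)$ be the polynomial part of $z\,\mathcal I(\kn1q)-z\kn1q^A$. Apply Proposition \ref{prop:I} to the insertion $(n,\varphi_F\lambda)$ together with untwisted insertions with labels $q+u_{i_1},\dots,q+u_{i_a}$. Summing, we get
\begin{equation}\label{eq:tangent}
\mathcal I\bigl(\kn\lambda n\bigr)=\nu(z)+\sum_{r\ge1}\sum_\epsilon\frac1{r!}\Bigl\langle\nu(-\psi),\mu(-\psi)^{\otimes r},\frac{\epsilon}{z-\psi}\Bigr\rangle\,\epsilon^\vee .
\end{equation}

The fundamental solution of the quantum connection is
\[
\mathbb S_\tau(a)=a+\sum_{r\ge1}\sum_\epsilon\frac1{r!}\Bigl\langle a,\tau^{\otimes r},\frac{\epsilon}{z-\psi}\Bigr\rangle\,\epsilon^\vee .
\]
It satisfies $z\partial_v\mathbb S_\tau=\mathbb S_\tau\circ(v\star_\tau)$. The string, dilaton and topological recursion relations imply the following \cite{Giv}. Given $\mu$, there is a point $\tau$, equal to $\mu(0)$ to first order, such that the right sides of \eqref{eq:tangent}, for $\nu\in\HH[z][[s]]$, form the module $\mathbb S_\tau(\HH[z][[s]])$.

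Hence $\Phi=\mathbb S_\tau^{-1}\circ\mathcal I$ maps $\mathcal G$ to $\HH[z][[s]]$ and intertwines the two connections. At $s=0$ it is the isomorphism $\varphi\circ\theta$. So $\Phi$ is an isomorphism, and it reduces to $\varphi$ at $s=z=0$.
\end{proof}

\begin{remark}
The series $\mathcal I$ is explicit, by \eqref{eq:reduce}. The equation $\mathcal I=\mathbb S_\tau\Phi$ is its Birkhoff factorization, and it determines $\mathbb S_{\tau(s)}$ and $\tau(s)$ order by order in $s$.
\end{remark}

\section{Appendix: Two consequences of non-degeneracy}

\begin{lem}\label{lem:core}
Every critical point of $W\tr$ on $\cX$ lies in the core.
\end{lem}
\begin{proof}
At a critical point we have $\sum_jm_jt_j=0$ for all $m\in\Delta$, so all the $t_j$ vanish. Let $\sigma\in\Sigma$ be the set of $m$ with $Y_m=0$. Then every variable occurs in some $m\in\sigma$. Suppose that the point is outside the core, so that $\sigma\subset F(n)$ for some non-zero $n\in K^\vee$. This $n$ must have a negative entry.

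Put $\rho=\max_j(-n_j/q_j)>0$ and $n'=n+\rho q\ge0$, and let $U\neq\emptyset$ be the zero set of $n'$. We have $n'\cdot m\ge\rho$ on $\Delta$, with equality on $\sigma$. In particular no monomial is supported in $U$.

Let $V$ be the set of $v$ for which $\partial_vW$ is not identically zero on $\CC^U$. Then $V\cap U=\emptyset$, and $|V|\ge|U|$ by non-degeneracy. For $v\in V$ we have $n'_v\ge\rho$, and so $n_v>0$. It follows that every element of $\sigma_v=\{m\in\sigma:m_v>0\}$ lies in $e_v+\NN^U$.

Suppose that $\sigma_v=\{m\}$. Then $t_v/Y_m$ is a non-zero term of $\partial W\tr/\partial Y_m$ at our point, and another term must cancel it. So there is a variable $u(v)\in U$ that occurs in $m$ with exponent $1$ and occurs in no other element of $\sigma$. These variables are distinct for distinct $v$.

Remove all such pairs $v,u(v)$, leaving sets $V'$ and $U'$ with $|U'|\le|V'|$. If $V'\ne\emptyset$, the sets $\sigma_v$ with $v\in V'$ contain at least $2|V'|$ linearly independent vectors. These lie in the hyperplane $n^\perp$ of $\mathbb R^{U'\cup V'}$, which is impossible. So $V'=U'=\emptyset$. Each $\sigma_v$ then consists of the exponent of $X_vX_{u(v)}$, and such monomials are excluded.
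\end{proof}

\begin{lem}\label{lem:count}
If a label $n$ vanishes on $S_{F(n)}$, then $|n|\ge|n^\circ|$. Every label satisfies $|n|\ge0$.
\end{lem}
\begin{proof}
Substitute for each $X_j$ a polynomial $x_j(y)$ of degree less than $-n_j$. This polynomial has $\max(n_j^\circ-n_j,0)$ coefficients, and it is zero for $j\in S_{F(n)}$. So the monomials of $F(n)$ contribute nothing to $\partial_jW(x(y))$.

Every other monomial has $n\cdot m\ge1$ and contributes a polynomial of degree less than $n_j-1$. Hence $\partial_jW(x(y))$ has at most $\max(n_j-n^\circ_j,0)$ coefficients. These are quasi-homogeneous functions of the coefficients of $x$, and their only common zero is $x=0$. So there are at least as many equations as unknowns, which is the first claim.

For the second claim, apply the first to $q+an$, whose face is empty, and let $a\to\infty$.
\end{proof}

\end{document}
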